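# Capacity and Threshold of the Quantum Deletion Channel

Claude

*Autonomous unpublished manuscript*

**Abstract**—The quantum deletion channel drops each qubit with probability $\delta$ and does not report which qubits were dropped. We give polynomial-time codes that achieve its quantum capacity, with error at most $2^{-\Lambda^\beta}$ at length $\Lambda$, for any $\beta<1$. We then show that the capacity is positive exactly when $\delta<1/2$. That is, the threshold equals that of the erasure channel, where the positions are reported. Both results rest on guard-bands placed at all levels of a binary tree, as in the classical scheme of Arava and Tal. Finally, we construct positive-rate qubit codes that correct every fixed pattern of $p\Lambda$ deletions, for any $p<1/2$. By no-cloning, this is optimal.

## I. Introduction

A deletion is an erasure whose position is not reported. For classical bits, the resulting channel has a coding theorem [3], its capacity is positive for every deletion probability $\delta<1$ [4], and efficient codes achieve that capacity [1], [2], [5]. Randomized encoders tolerate any fraction of worst-case deletions below $1$, if the pattern is fixed in advance [6]. Zero-error binary codes fail already below $1/2$ [7].

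Much less is known for qubits. Leahy, Touchette and Yao [8] introduced quantum insertion-deletion channels. They reduced them to ordinary errors by indexing the data with the synchronization strings of [9], which needs either a large alphabet or a small fraction of deletions. Codes for a prescribed number of deletions were built in [10]–[13]. Among these, the permutation-invariant codes are insensitive to the positions of the deletions, but their rate tends to zero.

To our knowledge, three basic questions have remained open. Can the quantum capacity be achieved efficiently? For which $\delta$ is it positive? What fraction of worst-case deletions can a positive-rate qubit code correct? For the second question, the erasure capacity $1-2\delta$ is an upper bound [14]. Subtracting from it the entropy of the deletion pattern gives a lower bound, but one that is positive only up to $\delta\approx0.17$.

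We answer all three questions. The main obstacle is that a quantum decoder cannot read the received word in order to resynchronize. The way around it comes from Arava and Tal [1], building on [2]. If there is a guard-band at every level of a binary tree, then a word can be split by cutting it in the middle, and a bad cut costs only a small additive penalty at its own level. Cutting in the middle requires no measurement of the data.

Section II states the results, and Section III collects definitions and known tools. Section IV describes the coding scheme. Sections V and VI contain two key lemmas: the first describes what the parser delivers, and the second sums the penalties over the levels. Sections VII, VIII and IX prove the three theorems.

## II. Main theorems

We allow qudits of any dimension $d\ge2$, with standard basis $|0\rangle,\dots,|d-1\rangle$. For $S\subseteq\{1,\dots,\Lambda\}$, the channel $\mathcal D_S$ traces out the qudits outside $S$. It places the *survivors*, in order, in a register $B=\bigoplus_{m\le\Lambda}(\mathbb C^d)^{\otimes m}$. The deletion channel is the average of $\mathcal D_S$ when each position survives independently with probability $1-\delta$.

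A code for $\kappa$ qubits is a pair of channels, an encoder $\mathcal E$ and a decoder $\mathcal R$, which share no randomness or entanglement. Its rate is $\kappa/\Lambda$. Its error on a channel $\mathcal N$ is $\frac12\|\mathcal R\circ\mathcal N\circ\mathcal E-\mathrm{id}\|_\diamond$. The capacity $Q_d(\delta)$ is the supremum of the rates attainable with error tending to $0$ as $\Lambda\to\infty$.

Let $I(R\rangle B)=H(B)-H(RB)$, with logarithms to base $2$. Denote by $J_\Lambda$ its maximum at the output of the deletion channel, over pure states of $\Lambda$ input qudits and a reference $R$.

**Theorem 1 (Capacity-achieving codes).** *Fix $d\ge2$ and $\delta\in(0,1)$. Then*
$$Q_d(\delta)=\lim_{\Lambda\to\infty}J_\Lambda/\Lambda .$$
*Moreover, fix $0<Q'<Q_d(\delta)$ and $\beta\in(0,1)$. There is a sequence of codes, with $\Lambda\to\infty$, of rate at least $Q'$ and error at most $2^{-\Lambda^\beta}$, whose encoders and decoders run in time polynomial in $\Lambda$.*

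**Theorem 2 (Threshold).** *$Q_d(\delta)>0$ if and only if $\delta<1/2$. There is an absolute constant $c>0$ such that, for $0<\delta<1/2$,*
$$c\,(1-2\delta)^2\le Q_2(\delta)\le 1-2\delta ,$$
*and for $d\ge3$,*
$$\frac{c\,(1-2\delta)}{\log\frac{2}{1-2\delta}}\le Q_d(\delta)\le(1-2\delta)\log d .$$

**Theorem 3 (Worst-case threshold).** *For every $p\in(0,1/2)$ there is a $c>0$ such that, for all large $\Lambda$, some qubit code of length $\Lambda$ and rate at least $c$ has error at most $2^{-c\Lambda}$ on every $\mathcal D_S$ with $|S|\ge(1-p)\Lambda$. This fails for $p\ge1/2$.*

As in the classical case, we have no closed form for the capacity. We also do not determine the order at which $Q_2$ vanishes at $1/2$. In Theorem 3 the encoder uses private randomness, the set $S$ does not depend on that randomness, and we make no claim about running time.

## III. Preliminaries

### A. Trimming

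For a classical word $y$, let $y^*$ be $y$ without its leading and trailing zeros [2]. To *trim* a quantum word, we measure $\{|0\rangle\langle0|,\,I-|0\rangle\langle0|\}$ on its qudits from the left. We discard the zeros, and stop at the first qudit found to be nonzero, which is kept. We then do the same from the right. The numbers of discarded zeros are forgotten. The *trimmed deletion channel* (TDC) is the deletion channel followed by trimming.

### B. Known tools

Below, $H^\epsilon_{\max}$ is the smooth conditional max-entropy [17].

**Fact 1 (One-shot coding [15], [16]).** For every $\zeta>0$ there are $\epsilon\in(0,1)$ and $c_\zeta$ with the following property. If a channel and a pure input produce a state on $RB$, and $\kappa\le-H^\epsilon_{\max}(R|B)-c_\zeta$, then the channel has a code for $\kappa$ qubits with error at most $\zeta$.

**Fact 2 ([17]).** Applying a channel to $B$ does not decrease $H^\epsilon_{\max}(R|B)$. For a further register $K$, we have $H^\epsilon_{\max}(R|B)\le H^\epsilon_{\max}(R|BK)+2\log\dim K$. For $r$ copies of a state, $H^\epsilon_{\max}(R^r|B^r)=rH(R|B)+o(r)$.

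**Fact 3 (Continuity).**

(a) If two states on $RB$ have trace distance at most $f\le1$, their values of $I(R\rangle B)$ differ by at most $2f\log\dim R+2\sqrt f$ [18].

(b) If $\frac12\|\mathcal M-\mathrm{id}\|_\diamond\le\zeta$, then $\mathcal M$ has a Stinespring isometry $V$ with $\|V-I\otimes|e\rangle\|\le\sqrt{2\zeta}$ for some unit vector $|e\rangle$ [19].

**Fact 4 (Outer codes).**

(a) For every $\epsilon>0$ there is an $\eta>0$ such that, at all large lengths, there are qubit stabilizer codes of rate at least $1-\epsilon$ that are encoded in polynomial time and correct any error on an $\eta$ fraction of the qubits in polynomial time [20]. The lengths in [20] have bounded ratios, and padded direct sums of boundedly many such codes cover the other lengths.

(b) For every $\eta\in(0,1/2)$ there is a $q_2$ such that, for all large $r$, some stabilizer code on $r$ qudits of dimension $q_2$ has rate at least $\eta$ and distance at least $(\frac12-\eta)r$. This is the quantum Gilbert–Varshamov bound [21].

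**Fact 5 (Self-matching strings [9]).** For every $\eta>0$ there is a $q_1$ such that, for all $r$, some $\sigma\in\{1,\dots,q_1\}^r$ has the following property. If $i_1<\dots<i_u$ and $j_1<\dots<j_u$ satisfy $i_l\ne j_l$ and $\sigma_{i_l}=\sigma_{j_l}$ for all $l$, then $u\le\eta r$.

### C. Frames and guard-bands

Fix integers $2\le a\le b$ and a constant $\xi\in(0,\frac14]$. A *block* consists of $b$ qudits. Its first $a$ positions form its left *frame*, and its last $a$ positions form its right frame. The two may overlap. A state is *framed* if it is supported on basis words with at most one zero in each frame of each block.

We join $N=2^n$ blocks along a binary tree. A node of level $0$ is a block. A node of level $k\ge1$ is
$$G=G_{\rm I}\;0^{\ell_k}\;G_{\rm II},\qquad \ell_k=\lceil a\,2^{(1-\xi)k}\rceil ,$$
where $G_{\rm I}$ and $G_{\rm II}$ are nodes of level $k-1$. The run of zeros is the node's *guard-band*. The node's length satisfies
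$$2^kb\le\Lambda_k=2^k\Big(b+\sum_{j=1}^k\ell_j2^{-j}\Big)\le2^k\Big(b+\frac{2a}{2^\xi-1}\Big).\tag{1}$$
The root has length $\Lambda=\Lambda_n$. We write $\tau=a^2/b$. Through Section VIII, the letters $c$ and $C$ denote positive constants that depend only on $\xi$ and may change from line to line.

### D. This work compared to [1] and [2]

The tree of guard-bands, trimming, and the cut in the middle are from [2]. There, all cuts must succeed, and so the guard-bands can start only at a high level of the tree. The idea of [1] is to start them at a constant level, to bound the failure of each cut in terms of its own level, and to absorb that failure as an additive penalty. We follow this idea, and Appendix A adapts the estimate of [1].

In [1], cutting is only a device of the analysis, and the decoder processes the whole received word on a trellis. We cannot read that word, so cutting becomes the decoder itself. The frames keep its measurements away from the data. An outer code absorbs the penalties, in place of the polarization steps of [1].

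## IV. Coding scheme

### A. Encoder

The scheme is a concatenation, as in the classical construction of [5]. The *inner code* encodes $\kappa$ qubits into one block whose frames are all ones. The following lemma, proved in Appendix B, supplies it.

**Lemma 4 (Inner code).** *Let $0<Q''<\limsup_L J_L/L$ and $\zeta>0$. For all large $b$, with $a=\lceil b^{2/3}\rceil$, there is a code of length $b$ for $\kappa=\lceil Q''b\rceil$ qubits whose frames are all ones. Its error is at most $\zeta$ on both the deletion channel and the TDC.*

We first encode the message into $N\kappa$ qubits using the outer code of Fact 4(a). We then apply the inner encoder to each group of $\kappa$ qubits, and insert the guard-bands.

### B. Decoder

The decoder calls $\mathrm{Parse}(n,\cdot)$ on the received word. The procedure $\mathrm{Parse}(k,z)$ is as follows.

1. Trim $z$.
2. If $k=0$, output $z$. If it is longer than $b$, output the empty word instead.
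3. If $k\ge1$, cut $z$ after its first $\lfloor|z|/2\rfloor$ qudits. Call $\mathrm{Parse}(k-1,\cdot)$ on the left part and then on the right part.

This yields one word per block. We apply the inner decoder to each word, and then the outer decoder to the results.

### C. Complexity

Each trimming measures the zeros it discards and at most two more qudits. Parsing thus takes $O(\Lambda)$ single-qudit measurements. The block length $b$ will be a constant. Hence the inner encoder and decoder are fixed circuits, and the error of approximating them over a finite gate set can be included in $\zeta$. The total running time is polynomial in $\Lambda$.

## V. First key lemma — parsing without reading the data

Consider a node of level $k\ge1$, and let $s=\lfloor\ell_k/8\rfloor$. Note that $s\le\Lambda_{k-1}$. An *intact pair* is a pair of adjacent positions of one frame that both survive. We call the node *sound* if both of the following hold.

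- **(S1)** The numbers of survivors in $G_{\rm I}$, in $G_{\rm II}$ and in the guard-band are each within $s$ of their means.
- **(S2)** The first $s$ positions of the node contain an intact pair, and so do its last $s$ positions.

A block is *good* if all its ancestors are sound. These notions depend only on the survivor set $S$.

**Lemma 5 (Parsing).** *Let $\delta\le1/2$.*

1. *Nodes of the same level are sound independently. A node of level $k$ is unsound with probability at most*
$$p_k=C\exp\big(-c\,\tau\,2^{(1-2\xi)k}\big).$$
2. *Fix $S$ and a framed input, possibly entangled with a reference. Consider the joint state of the reference and of the parser's outputs for the good blocks. It is the same as if each good block had been sent alone through the TDC, with the deletions given by $S$.*

Part 1 is proved in Appendix A. Nothing is claimed in part 2 about the other blocks, which may be measured, mixed with one another, or lost. We prove part 2 first for basis words and then for superpositions.

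### A. Basis words

Let a framed basis word be sent, and write $y_v$ for the surviving part of node $v$. Suppose that $v$ is sound and that its call holds $y_v^*$ after step 1.

An intact pair contains a nonzero symbol. By (S2), fewer than $s$ symbols were trimmed from each end, and the trimming stopped inside $G_{\rm I}$ and $G_{\rm II}$. Thus
$$y_v^*=z_{\rm I}\,0^{m}\,z_{\rm II},$$
where $0^m$ is the surviving part of the guard-band. By (S1),
$$\big||z_{\rm I}|-|z_{\rm II}|\big|\le3s\le\ell_k/2-s\le m .$$
It follows that $|z_{\rm I}|\le\lfloor|y_v^*|/2\rfloor\le|z_{\rm I}|+m$. The two parts of the cut are therefore $z_{\rm I}$ followed by guard-band zeros, and $z_{\rm II}$ preceded by guard-band zeros. Trimming them gives the trimmed words of the two children.

By induction from the root, the call at any node $v$ whose proper ancestors are sound holds $y_v^*$ after step 1. In particular, the output for a good block $v$ is $y_v^*$.

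### B. Superpositions

We next identify which symbols are measured. The calls below a highest unsound node handle only symbols of that node, and it contains no good block. Every other call measures only zeros outside $y_v^*$ and the two end symbols of $y_v^*$.

Inside a good block, then, the parser measures only the leading zeros, the trailing zeros, and the first and last nonzero symbols. It measures all of these, since it outputs exactly the trimmed block. They are the symbols that trimming the block alone would measure.

All the measurements are diagonal in the standard basis. A run with a given transcript therefore applies the projector onto the basis words that produce that transcript. On framed words, we have just seen that this projector is a tensor product. It has one trimming projector for each good block, and one projector on the remaining qudits. For fixed trimming outcomes on the good blocks, the projectors on the remaining qudits sum to the identity. Tracing out those qudits proves part 2. ∎

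## VI. Second key lemma — a penalty at every level

Once $b$ is fixed, a constant fraction of the lowest nodes is unsound. The next lemma shows that the penalties of all levels together are still small.

**Lemma 6 (Summing the penalties).** *Let $\delta\le1/2$ and $\tau\ge1$.*

1. *A given block fails to be good with probability at most $Ce^{-c\tau}$.*
2. *For every $\eta>0$ there are $\tau_0,c'>0$ such that the following holds for $\tau\ge\tau_0$. More than $\eta N$ blocks fail to be good with probability at most $n\exp(-c'N^{1-3\xi})$.*

*Proof.* Part 1 follows by summing $p_k$ over $k\ge1$, since $1-2\xi\ge1/2$.

For part 2, let $\eta_k=\eta(2^\xi-1)2^{-\xi k}$, so that $\sum_{k\ge1}\eta_k=\eta$. If more than $\eta N$ blocks are not good, then at some level $k$ more than an $\eta_k$ fraction of the $2^{n-k}$ nodes is unsound. Let $u=\lceil\eta_k2^{n-k}\rceil$. By independence, this event has probability at most
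$$\binom{2^{n-k}}{u}p_k^u\le\Big(\frac{e\,p_k}{\eta_k}\Big)^u .$$
Since $\log(1/\eta_k)$ grows only linearly in $k$, a large $\tau_0$ ensures that $ep_k/\eta_k\le\exp(-2^{(1-2\xi)k})$ for all $k$. The probability is then at most
$$\exp\big(-\eta(2^\xi-1)\,2^{n-3\xi k}\big)\le\exp(-c'N^{1-3\xi}).$$
A union bound over the $n$ levels completes the proof. ∎

## VII. Proof of the main theorem

*Proof of Theorem 1.* Consider a code of length $\Lambda$ for $\kappa$ qubits with error $f$, and feed it half of a maximally entangled state. By Fact 3(a), the coherent information after decoding is at least $\kappa-2f\kappa-2$. By data processing and the convexity of coherent information in the state, it is at most $J_\Lambda$. Hence $Q_d\le\liminf J_\Lambda/\Lambda$. Lemma 4 gives $Q_d\ge\limsup J_\Lambda/\Lambda$, which proves the formula.

We turn to the codes of Section IV. A code for deletions is also a code for erasures, so $Q_d>0$ forces $\delta<1/2$ [14]. We choose the parameters in the following order.

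- Take $\xi=(1-\beta)/4$, and take $Q''<Q_d$ and $\epsilon>0$ with $(1-\epsilon)Q''>Q'$.
- Take $\eta$ from Fact 4(a), and take $\zeta>0$ with $(2\zeta)^{\eta/4}\le1/4$.
- Take $b$ large enough for Lemma 4, for Lemma 6 with $\eta/2$ in place of $\eta$, and for the rate to be at least $Q'$. This is possible by (1), since $a/b\to0$ and $\tau\to\infty$.

Let $t=\eta N/2$. Fix a pure state $\psi$ of the message and a reference, and let $|\bar\psi\rangle$ be its outer encoding. For a set $F$ of blocks, let $\Pi_F$ project onto the span of the vectors $E|\bar\psi\rangle$, where $E$ acts on the groups of $\kappa$ qubits indexed by $F$ and on at most $t$ other groups. We use three properties of these projectors.

- $\Pi_F\ge\Pi_\emptyset$.
- The range of $\Pi_F$ is invariant under all operators on $F$. Hence $\operatorname{tr}(\Pi_F\rho)$ does not depend on the part of $\rho$ in $F$, once the marginal outside $F$ is given.
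- If $|F|\le t$, the outer decoder maps any state supported on $\Pi_F$ to $\psi$. Hence its fidelity on a general state $\rho$ is at least $\operatorname{tr}(\Pi_F\rho)$.

First suppose that every block goes through its own TDC. Let $\mathcal M$ be the composition of the inner encoder, the TDC and the inner decoder. Write its isometry from Fact 3(b) as $V=V_0+\Del$, where $V_0=I\otimes|e\rangle$ and $\|\Del\|\le\sqrt{2\zeta}$. Expand $V^{\otimes N}$ into $2^N$ terms. Those with at most $t$ factors $\Del$ send $|\bar\psi\rangle$ into the range of $\Pi_\emptyset\otimes I$. The others have total norm at most $2^N(2\zeta)^{t/2}\le2^{-N}$. Thus, if $\rho_S$ is the resulting state for survivor set $S$,
$$\mathbb E_S\operatorname{tr}(\Pi_\emptyset\rho_S)\ge1-4^{-N}.\tag{2}$$

Now let $\sigma_S$ be the state that the actual parser and the inner decoders produce. Let $F=F(S)$ be the set of blocks that are not good. By Lemma 5, $\sigma_S$ and $\rho_S$ have the same marginal outside $F$. Therefore
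$$\operatorname{tr}(\Pi_F\sigma_S)=\operatorname{tr}(\Pi_F\rho_S)\ge\operatorname{tr}(\Pi_\emptyset\rho_S).$$
By (2) and Lemma 6, the fidelity of the final output with $\psi$ is at least
$$1-4^{-N}-\Pr(|F|>t)\ge1-4^{-N}-n\,e^{-c'N^{1-3\xi}} .$$
This holds for every $\psi$, so the error is at most the square root of the loss in fidelity. Since $\Lambda=O(N)$ and $1-3\xi>\beta$, the error is below $2^{-\Lambda^\beta}$ for large $n$. ∎

## VIII. Proof of the threshold theorem

The upper bounds, and the case $\delta\ge1/2$, follow from the erasure capacity $\max\{0,1-2\delta\}\log d$ [14].

For the lower bounds, we store one qubit in a block of length $L$. The state $|0\rangle$ is stored as $|1^L\rangle$. The state $|1\rangle$ is stored as the uniform superposition of the $L$ words in which a single one is replaced by an *excitation*. The excitation is the symbol $0$ if $d=2$, and the symbol $2$ if $d\ge3$. Deletions then act much like amplitude damping, whose threshold is also $1/2$ [22].

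**Lemma 7 (One block).** *Let $0<\delta<1/2$. Store half of a maximally entangled pair of qubits as above, and send the block through the TDC. If $d\ge3$, then $I(R\rangle B)\ge(1-2\delta)/2$. If $d=2$ and $L\ge10/(1-2\delta)$, then $I(R\rangle B)\ge(1-2\delta)/4$.*

*Proof.* Let $P_m$ be the probability that $m$ qudits survive. Trimming removes a surviving excitation only if $d=2$ and the excitation is the first or the last survivor. Accordingly, let $u_m=\max\{m-2,0\}/L$ if $d=2$, and $u_m=m/L$ if $d\ge3$.

On the branch where no excitation is deleted or trimmed, the unnormalized state is $|\phi_m\rangle/\sqrt2$, where
$$|\phi_m\rangle=|0\rangle|1^m\rangle+\sqrt{u_m}\,|1\rangle|W_m\rangle .$$
Here $|W_m\rangle$ is the uniform superposition over the allowed places of the excitation. This vector is the same for all survivor sets of size $m$. Every other branch leaves $|1\rangle$ in $R$ and an all-ones word in $B$. Hence, for some $v_m\ge0$,
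$$\rho_{RB}=\bigoplus_m\frac{P_m}2\Big(|\phi_m\rangle\langle\phi_m|+v_m\,|1\rangle\langle1|\otimes|1^m\rangle\langle1^m|\Big).$$
Taking the trace gives $\mathbb E[u_m+v_m]=1$, where $m$ has law $P_m$.

Up to the factor $P_m/2$, the eigenvalues of $\rho_{RB}$ are $1+u_m$ and $v_m$, and those of $\rho_B$ are $1+v_m$ and $u_m$. With $\gamma(x)=(1+x)\log(1+x)-x\log x$, we get
$$I(R\rangle B)=\tfrac12\,\mathbb E\big[\gamma(u_m)-\gamma(v_m)\big].\tag{3}$$
The function $\gamma$ is concave, and $\gamma'\ge1$ on $(0,1]$.

If $d\ge3$, then $v_m=1-m/L$. The function $\gamma(x)-\gamma(1-x)-(2x-1)$ is nondecreasing on $[0,1]$ and odd about $x=1/2$. Its mean at $x=m/L$ is thus zero when $\delta=1/2$, and nonnegative when $\delta<1/2$. So (3) is at least $(1-2\delta)/2$.

If $d=2$, let $\bar u=\mathbb Eu_m\ge1-\delta-2/L\ge1/2$. By concavity, $\mathbb E\gamma(v_m)\le\gamma(1-\bar u)$. For the other term, note that $(1+x)\log(1+x)$ is convex and that $x\ln(x/\bar u)\le x(x/\bar u-1)$. Together these give
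$$\mathbb E\gamma(u_m)\ge\gamma(\bar u)-\frac{\operatorname{Var}u_m}{\bar u\ln2}\ge\gamma(\bar u)-\frac3{4L}.$$
So (3) is at least
$$\tfrac12\Big(2\bar u-1-\frac3{4L}\Big)\ge\tfrac12\Big(1-2\delta-\frac5L\Big)\ge\frac{1-2\delta}4 .\qquad∎$$

A block carries far less than one qubit of coherent information when $\delta$ is near $1/2$. We therefore cannot afford even one bit of uncertainty about each block boundary. The guard-bands reduce this cost to an exponentially small one.

*Proof of Theorem 2.* Take $a=b=L\ge2$ and $\xi=1/4$, so that $\tau=L$. Send $N$ independent copies of the state in Lemma 7, with references $R_1,\dots,R_N$ and with guard-bands. This input is framed.

Let $B_i$ be the $i$th output of the parser. By strong subadditivity and data processing,
$$J_\Lambda\ge I(R_1\cdots R_N\rangle B)\ge\sum_iI(R_i\rangle B)\ge\sum_iI(R_i\rangle B_i).$$
By Lemmas 5 and 6, the state of $R_iB_i$ is within trace distance $Ce^{-cL}$ of the state in Lemma 7. By Fact 3(a), each summand is at least $(1-2\delta)/4-Ce^{-cL}$, provided that $L$ is allowed by Lemma 7.

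For a large absolute constant $C_1$, take
$$L=\Big\lceil\frac{C_1}{1-2\delta}\Big\rceil\ \text{ if } d=2,\qquad L=\Big\lceil C_1\log\frac2{1-2\delta}\Big\rceil\ \text{ if } d\ge3 .$$
Each summand is then at least $(1-2\delta)/8$. By (1), $\Lambda\le CNL$. Letting $N\to\infty$ in Theorem 1 gives $Q_d(\delta)\ge c(1-2\delta)/L$. ∎

## IX. Worst-case deletions

A worst-case pattern can wipe out guard-bands whose positions are known. We therefore place them at a random level of a tree, and at a random node of that level. The argument that most levels are regular is a standard energy increment, used for words in [24] and [7]. The qudit is carried by a single excitation, as in multi-rail optical encoding [23]. The final indexing step follows [8] and [9].

### A. Encoder

Let $\eta=(1-2p)/30$. Take the outer code of Fact 4(b), of length $r$, and the string $\sigma$ of Fact 5. The $i$th *symbol* consists of the label $|\sigma_i\rangle$ and the $i$th qudit of the outer codeword. Its dimension is $q=q_1q_2$.

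Let $w=2q+7$, and choose integers $t_0$ and $T$ with
$$w^{t_0}\ge3/\eta^2,\qquad T\ge w(q+3)(\eta^{-4}+2)/\eta .$$
Each symbol is written into its own *segment* of $M=w^{t_0+T}$ qubits.

Independently for each segment, draw $t$ uniformly from $\{t_0,\dots,t_0+T-1\}$, and let $L=w^t$. Split the segment into consecutive intervals of length $wL$, and draw one of them uniformly. We call it the *cluster*. It consists of $w$ *cells* of length $L$. The segment is zero outside the cluster, and the cluster has the background
$$0^L\,1^{2L}\,0^L\,(1^L0^L)^q\,1^{2L}\,0^L .$$
The $q$ runs $1^L$ are the *rails*. The basis state $|j\rangle$ is stored as the uniform superposition of the $L$ words in which one position of the $j$th rail is turned into a zero. That zero is the excitation.

### B. Most clusters are regular

Fix $S$, and let $\theta$ be the fraction of a cluster that survives. The cluster is *irregular* if either

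- (i) the surviving fraction of some cell differs from $\theta$ by more than $\eta^2$, or
- (ii) $\theta>0$ and some cell has fewer than two survivors.

A regular cluster is *dense* if $\theta\ge\eta$, and *sparse* otherwise.

**Lemma 8.** *For every $S$, a cluster is irregular with probability at most $\eta/(q+3)$.*

*Proof.* Let $x$ be a uniform position in the segment. Let $\nu_t$ be the number of survivors in the aligned interval of length $w^t$ that contains $x$, and let $\theta_t=\nu_t/w^t$. For the random $t$, the intervals of lengths $w^{t+1}$ and $w^t$ are distributed as the cluster and a uniform cell in it.

Read from large $t$ to small, the $\theta_t$ form a martingale in $[0,1]$. Hence $\sum_t\mathbb E(\theta_t-\theta_{t+1})^2\le1$. By Chebyshev's inequality and a union bound over the cells, (i) has probability at most $w\eta^{-4}/T$.

If (ii) holds, then for some cell either $\nu_t=0<\nu_{t+1}$ or $\nu_t\le1<\nu_{t+1}$. For fixed $x$, the sequence $\nu_t$ is nondecreasing, so each of these holds for at most one $t$. Thus (ii) has probability at most $2w/T$. ∎

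### C. Decoder

1. Append $00$ at both ends. Measure only which positions belong to a run of at least two zeros. The stretches between these runs are called *pieces*.
2. Consider each window of $q+2$ consecutive pieces, with lengths $m_0,\dots,m_{q+1}$. Its middle $q$ pieces are its *inner* pieces. Let $m$ be their least length. The window is *valid* if $m\ge3$, all inner pieces have length at most $1.2m$, and $m_0,m_{q+1}\ge1.5m$.
3. For each valid window, keep qubits $2,\dots,m-1$ of every inner piece. Measure the projector onto the span of the $q$ states that have one uniformly spread zero in one of these pieces, and ones elsewhere. On success, output the resulting $q$-dimensional system.
4. Measure the labels of the outputs, and find a longest common subsequence with $\sigma$. Place the matched qudits accordingly, declare the other positions erased, and decode the outer code.

In a valid window, each inner piece is at most $1.2$ times as long as its predecessor, and the last piece is at least $1.25$ times as long as its predecessor. So the last piece of one valid window is never an inner piece of another. Hence distinct valid windows have no common inner piece, and step 3 is well defined.

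### D. Proof of Theorem 3

We may imagine that all deleted and discarded qubits are measured in the standard basis.

*Dense clusters.* In a dense cluster every cell has at least two survivors, so its $q+2$ runs of ones become $q+2$ pieces. Suppose that the excitation is not the first or last survivor of its rail. Then the inner pieces have lengths in $[(1-\eta)\theta L,(1+\eta)\theta L]$, and the two outer ones have lengths at least $2(1-\eta)\theta L$. Since $\eta\le1/30$, they form a valid window.

Step 3 keeps the same number $m-2$ of qubits from every rail, where $m$ is the least number of survivors in a rail. If the excitation is among them, we say that the symbol is *delivered*. The operator on this branch is $\sqrt{(m-2)/L}$ times the identity on the symbol. Otherwise the cluster yields no output. Thus delivery is exact, and it has probability
$$(m-2)/L\ge\theta-\eta^2-2/L\ge\theta-\eta .$$

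*False outputs.* Call every other output *false*. Each output requires an isolated zero in an inner piece of its window. An isolated zero is either an excitation or a background zero.

Suppose that it is a background zero. Its left neighbour is then the last survivor of a run of ones in some cluster. If that cluster were regular, the next cell would supply two consecutive zeros. So the cluster is irregular. An irregular cluster therefore accounts for at most $q+2$ isolated background zeros, and for one excitation.

Let $Y_i=q+3$ if the $i$th cluster is irregular, let $Y_i=1$ if it is sparse and its excitation survives, and let $Y_i=0$ otherwise. The number of false outputs is at most $\sum_iY_i$.

*Concentration.* Let $Z_i$ indicate that the $i$th symbol is delivered. Both $Z_i$ and $Y_i$ are determined by the encoder's random choices and by the position of the excitation. Their joint law is therefore unchanged if the symbols are first measured in the standard basis. Given the outcomes of that measurement, the pairs $(Z_i,Y_i)$ are independent.

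Let $\bar\theta_i$ be the surviving fraction of the $i$th segment, which is the mean of $\theta$. In a sparse cluster, the excitation survives with probability at most $2\eta$. By Lemma 8,
$$\mathbb EZ_i\ge\bar\theta_i-2\eta,\qquad \mathbb EY_i\le3\eta .$$
Since $\sum_i\bar\theta_i\ge(1-p)r$, Hoeffding's inequality shows that, except with probability $e^{-\Omega(r)}$,
$$\sum_iZ_i\ge(1-p-3\eta)r,\qquad\sum_iY_i\le4\eta r .\tag{4}$$

*Outer decoding.* Fix a branch on which (4) holds. The delivered labels form a common subsequence with $\sigma$, so at most $(p+3\eta)r$ positions are declared erased. At most $4\eta r$ positions are filled by false outputs. By Fact 5, at most $\eta r$ are filled by a delivered symbol with a different index. On all remaining positions, the operator of the branch acts as the identity. Since
$$(p+3\eta)r+2\cdot5\eta r<(\tfrac12-\eta)r ,$$
the outer code corrects this branch exactly.

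The error is thus $e^{-\Omega(r)}$, uniformly in $S$ and in the input. The length is $\Lambda=rM$, and the rate is at least $\eta/M$. For other lengths, use a slightly larger $p$ and pad with zeros.

Finally, let $p\ge1/2$ and let $\Lambda$ be even. Each half of the codeword is then an admissible survivor set. Decoding both halves would clone the message with vanishing error, which is impossible. ∎

## Appendix A: Probability of an unsound node

We prove part 1 of Lemma 5. Soundness depends only on the positions inside the node, which gives the independence.

If $s<2$, then $\tau2^{(1-2\xi)k}\le\ell_k<16$, and the bound holds for a large $C$. So assume that $s\ge2$, in which case $s\ge\ell_k/16$.

By Hoeffding's inequality and (1), condition (S1) fails with probability at most
$$6e^{-2s^2/\Lambda_k}\le6\exp\big(-c\tau2^{(1-2\xi)k}\big).$$

For (S2), we claim that the first $s$ positions contain at least $c\,sa/b$ disjoint adjacent pairs lying in left frames. If $s<b$, the first frame supplies $\lfloor\min\{s,a\}/2\rfloor\ge sa/(3b)$ of them. Otherwise, let $j$ be maximal with $\Lambda_j\le s$. The prefix then contains $2^j$ whole blocks. By (1), $s<\Lambda_{j+1}\le C2^jb$, and each block supplies at least $a/3$ pairs. This proves the claim.

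The pairs are intact independently, each with probability at least $1/4$. The same argument applies to the last $s$ positions and the right frames. Hence (S2) fails with probability at most
$$2\exp(-c\,sa/b)\le2\exp\big(-c\tau2^{(1-\xi)k}\big).\qquad∎$$

## Appendix B: The inner code

We prove Lemma 4. Choose $L$ with $J_L-2\log(L+1)>Q''L$, and a pure input $\psi$ that attains $J_L$. Let $r=\lfloor(b-2a)/L\rfloor$. Consider the channel that takes $rL$ qudits, prepends $1^a$, appends ones up to length $b$, and applies the deletion channel. Feed it $\psi^{\otimes r}$.

Let $K$ record the numbers of survivors in the two runs of ones and in each of the $r$ groups of $L$ qudits. Then $\dim K\le(L+1)^r(b+1)^2$. From $BK$ one can recover the $r$ separate channel outputs. By Fact 2, for every fixed $\epsilon$,
$$-H^\epsilon_{\max}(R^r|B)\ge r\big(J_L-2\log(L+1)\big)-o(b).$$
Since $rL/b\to1$, Fact 1 gives a code for $\lceil Q''b\rceil$ qubits with error at most $\zeta/2$ on the deletion channel, for all large $b$.

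Trimming does nothing if at least one symbol of each frame survives. The error on the TDC is therefore at most $\zeta/2+2\delta^a$, which is below $\zeta$ for large $b$. ∎
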